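# Space-time Fisher–Hartwig asymptotics and Liouville quantum gravity for every β

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ we prove Fisher–Hartwig asymptotics, with explicit constants and with singularities at arbitrary bulk space-time points, for Dyson Brownian motion on the line and on the circle, and for the height function of the Airy$_\beta$ line ensemble. We also prove the fixed-time formula for all one-cut regular $\beta$-ensembles. We deduce convergence to Gaussian multiplicative chaos in the whole subcritical phase, and the leading order of the maximum. In space-time the limit is the Liouville quantum gravity measure.

## 1. Introduction

Gorin and Zhang [GZ] proved that the height function of the Airy$_\beta$ line ensemble converges to the Gaussian free field after integration against test measures; see [DFZ] for $\beta=2$. A much finer question is whether the free field governs the exponential moments of the *unsmoothed* field. Such statements are called Fisher–Hartwig asymptotics. The best previous results are as follows.

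* **$\beta=2$, one time.** The asymptotics are known on the circle [DIK], on the line [Kr, BWW, Ch], and for the Airy point process [CC]. They lead to multiplicative chaos [We, BWW, CFLW]. Webb [We] conjectured the same convergence for $\beta$-ensembles.
* **$\beta=2$, several times.** Bourgade and Falconet [BF] obtained the asymptotics, and convergence to Liouville quantum gravity, for unitary Brownian motion. Keles [Ke] treated the Hermitian Ornstein–Uhlenbeck process. The extension to arbitrary $\beta$ is raised in [BF], whose proof uses determinantal structure.
* **General $\beta$, one time, on the circle.** Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] recently proved asymptotics conjectured by Forrester and Frankel [FF], with a power rate. Chaos convergence is due to Lambert and Najnudel [LN]. Both use independent Verblunsky coefficients.
* **General $\beta$ on the line.** Asymptotics were known for even integer exponents in the classical ensembles (see [CMNN, §1.5]), and there are chaos results for $\beta=1,4$ [Ki].

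To my knowledge, no multi-time formula was known for any $\beta\ne2$, and the formula on the line for general $\beta$ was open even at one time.

### 1.1 Results

Fix $\beta>0$. We consider three models with $N$ particles.

**(H)** The stationary Dyson Brownian motion
$$d\lambda_i=\sqrt{\tfrac2{\beta N}}\,dB_i+\frac1N\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}-\frac{\lambda_i}2dt,\qquad \rho(x)=\frac{\sqrt{4-x^2}}{2\pi}.$$

**(C)** Its stationary analogue on $\mathbb R/2\pi\mathbb Z$, with drift $\frac1{2N}\sum_{j\neq i}\cot\frac{\lambda_i-\lambda_j}2$ and $\rho=1/2\pi$.

**(V)** The ensemble with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\frac{\beta N}2\sum V(\lambda_i)}$, at the single time $t=0$. Here $V$ is real analytic, $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$, and $V$ is one-cut regular. This means that the equilibrium density $\rho$ is $\sqrt{4-x^2}$ times a positive function on $[-2,2]$, and that the Euler–Lagrange inequality is strict outside $[-2,2]$.

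The *bulk* is $(-2,2)$, or the whole circle. Put $F_t(f)=\sum_j f(\lambda_j(t))-N\int f\rho$. For $\operatorname{Im}z>0$ let
$$\Phi_t(z)=F_t(\log(z-\cdot))\ \text{ on the line},\qquad \Phi_t(z)=\sum_j\log(1-e^{i(z-\lambda_j(t))})\ \text{ on the circle}.$$
At real $x$ we take boundary values. Then $\operatorname{Re}\Phi$ is the centered log-modulus of the characteristic polynomial, and $\operatorname{Im}\Phi/\pi$ is the centered counting function. For $q=a+ib$, the weight $\exp\operatorname{Re}(\bar q\,\Phi_t(x))$ has a root singularity of exponent $a$ and a jump of size $b$.

The macroscopic limit of $\Phi$ is a complex Gaussian field $\varphi$. Let $u(z)=(z-\sqrt{z^2-4})/2$, with $|u|<1$, on the line, and $u(z)=e^{iz}$ on the circle. In (H), $\mathbb E\varphi_t(z)=(\frac1\beta-\frac12)\log(1-u(z)^2)$. With $r=e^{-|t-t'|/2}$, the bilinear covariances are
$$\begin{aligned}\operatorname{Cov}\big(\varphi_t(z),\overline{\varphi_{t'}(w)}\big)&=-\tfrac2\beta\log\big(1-r\,u(z)\overline{u(w)}\big),\\ \operatorname{Cov}\big(\varphi_t(z),\varphi_{t'}(w)\big)&=-\tfrac2\beta\log\big(1-r\,u(z)u(w)\big).\end{aligned}\tag{1.1}$$
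In (C) the first formula holds, while the mean and the second covariance vanish. In (V) the covariances are those of (H), and the mean depends on $V$ [J].

For $a>-1$ define
$$c_\beta(q)=\lim_{N\to\infty}N^{-|q|^2/2\beta}\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)\,\Gamma(1+\beta j/2+a)}{|\Gamma(1+\beta j/2+q/2)|^2}.\tag{1.2}$$
The limit is positive and finite by Stirling's formula. By Morris's integral (see [BNR]), the product equals $\mathbb E\,e^{\operatorname{Re}\bar q\Phi_0(0)}$ in (C).

**Theorem 1.** *In (H), (C) or (V), let $(t_k,x_k)$, $1\le k\le m$, be distinct points with $x_k$ in the bulk. Let $q_k=a_k+ib_k$ with $a_k>-1$, and put $\gamma_k^2=|q_k|^2/\beta$. Let $\Psi_0=\sum_jF_{s_j}(f_j)$ be a finite sum with real $f_j\in C_c^\infty$, and let $\Psi_0^G$ be its Gaussian limit, jointly with $\varphi$. Then, as $N\to\infty$, locally uniformly in $(x_k,q_k)$,*
$$\mathbb E\exp\Big(\sum_k\operatorname{Re}\bar q_k\Phi_{t_k}(x_k)+\Psi_0\Big)\sim\prod_kc_\beta(q_k)\big(2\pi N\rho(x_k)\big)^{\gamma_k^2/2}\cdot\lim_{\eta\downarrow0}(2\eta)^{\sum_k\gamma_k^2/2}\,\mathcal G(\eta),\tag{1.3}$$
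*where $\mathcal G(\eta)=\mathbb E\exp\big(\sum_k\operatorname{Re}\bar q_k\varphi_{t_k}(x_k+i\eta)+\Psi_0^G\big)$.*

For example, let $\Psi_0=0$, $u_k=u(x_k)$ and $r_{kl}=e^{-|t_k-t_l|/2}$. In (C) the right side is
$$\prod_kc_\beta(q_k)N^{\gamma_k^2/2}\prod_{k<l}\big|(1-r_{kl}u_k\bar u_l)^{-\bar q_kq_l/\beta}\big|.$$
In (H) this is multiplied by
$$\prod_k(4-x_k^2)^{\gamma_k^2/2}\big|(1-u_k^2)^{(\frac1\beta-\frac12)\bar q_k-\bar q_k^2/2\beta}\big|\prod_{k<l}\big|(1-r_{kl}u_ku_l)^{-\bar q_k\bar q_l/\beta}\big|.$$

The Airy$_\beta$ line ensemble $(\mathcal A_i^\beta)$ is the locally uniform limit in law of $N^{2/3}(\lambda_i(N^{-1/3}t)-2)$ in (H), with particles in decreasing order [GXZ, HZ]. For $x<0$ put
$$H_T(t,x)=\#\{i:\mathcal A_i^\beta(\sqrt T\,t)>Tx\}-\tfrac2{3\pi}(T|x|)^{3/2},\qquad \Omega(t,x)=\tfrac t2+i\sqrt{|x|}.$$

**Theorem 2.** *Let $(t_k,x_k)\in\mathbb R\times\mathbb R_{<0}$ be distinct, $\Omega_k=\Omega(t_k,x_k)$, and $b_k\in\mathbb R$. As $T\to\infty$, locally uniformly in $(x_k,b_k)$,*
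$$\mathbb E\,e^{\pi\sum_kb_kH_T(t_k,x_k)}\sim\prod_kc_\beta(ib_k)\,(4T|x_k|)^{\frac{3b_k^2}{4\beta}}e^{\pi b_k(\frac1{2\beta}-\frac14)}\prod_{k<l}\left|\frac{\Omega_k-\overline{\Omega_l}}{\Omega_k-\Omega_l}\right|^{b_kb_l/\beta}.$$
*Moreover, $\mathbb EH_T(t,x)\to\frac1{2\beta}-\frac14$ and $\operatorname{Var}H_T(t,x)\sim\frac3{2\beta\pi^2}\log T$.*

The last two statements are the formulas predicted in [GZ, (1.3)–(1.4)].

For the next result, let $q=a+ib\neq0$ with $a\ge0$, and put $\gamma=|q|/\sqrt\beta$. In (H), (C) and (V), let $X(t,x)=\operatorname{Re}\bar q\Phi_t(x)$ and $n=N$. For the Airy$_\beta$ line ensemble, let $a=0$, $X=\pi bH_T$ and $n=T^{3/2}$; its bulk is $x<0$. Let $K$ be a compact bulk interval at a fixed time ($\dim K=1$) or, except in (V), a compact space-time rectangle in the bulk ($\dim K=2$).

**Theorem 3.**

1. *If $\gamma^2<2\dim K$, then $e^{X(\mathbf x)}d\mathbf x/\mathbb Ee^{X(\mathbf x)}$ converges in law, for the weak topology on $K$, to the Gaussian multiplicative chaos of the centered limit of $X$.*
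2. *For every $\gamma$, $\ \sup_KX/\log n\to\gamma\sqrt{2\dim K}$ in probability.*

For the Airy surface, the two-dimensional limit is, up to a deterministic density, the pullback by $\Omega$ of the $\gamma$-Liouville measure of the Dirichlet free field. On rectangles, $\sup_K|H_T|\sim\frac3{\pi\sqrt\beta}\log T$.

The one-time circular cases and the $\beta=2$ cases cited above are not new. Neither is part 2 for $\beta$-ensembles at one time [BLZ]. We obtain no rate of convergence and treat only positive weights.

### 1.2 Method

We replace each $\Phi(x)$ by
$$\Phi(x)-\Phi(x+iM/N)+\Phi(x+i/M).$$
At $M=\sqrt N$ nothing has changed. At fixed $M$ this is a microscopic observable plus a macroscopic one, and these decouple by a Mermin–Wagner argument.

In between, the tilted measure has relative entropy $O(\log^2M)$, uniformly in $N$. This bound controls the nonlinear terms of the loop equation. Through a reverse logarithmic Sobolev inequality, it also controls the influence of all other times. The loop equation then becomes a transport equation in $M$ and the positions $x_k$, with integrable error.

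The use of loop equations goes back to [J]. Separating local singularities and calibrating them by Selberg's integral is an idea of [BF].

## 2. Framework

Until Section 8 we treat (H), (C), and the following edge regime.

**(A)** Write (H) in the coordinates $(\lambda_i(\varepsilon t)-2)/\varepsilon^2$ and put $n=N\varepsilon^3$. Let $n\to\infty$ and $\varepsilon\to0$ along any sequence. The equilibrium density of particles is $n\rho$, where $\rho(x)=\sqrt{-x(4+\varepsilon^2x)}/2\pi$.

In (A) all coefficients multiplying $\Phi$ in an exponent are purely imaginary. Since $u=\exp(-\varepsilon\sqrt z+O(\varepsilon^3))$, the field $\operatorname{Im}\varphi$ has a limit, with mean and covariance
$$\Big(\frac1\beta-\frac12\Big)\arg\sqrt z,\qquad\frac1\beta\log\left|\frac{|t-t'|/2+\sqrt z+\sqrt w}{|t-t'|/2+\sqrt z+\overline{\sqrt w}}\right|.\tag{2.1}$$
In the other models put $n=N$.

Fix a compact bulk interval $J$ containing the points of interest in its interior. Let $\mathcal R=J+i(0,\eta_0]$, where $\eta_0=1$ until Section 8. We write $z=x+i\eta$ and omit time subscripts where possible. Throughout, $n$ is large, $\varepsilon$ is small, and constants are independent of both.

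A *smooth statistic* is a finite sum of terms $\operatorname{Re}\bar c\,\Phi_t(w)$ with $w\in\mathcal R$ and, except in (A), terms $F_t(f)$ with real $f\in C_c^\infty$. We prove (1.3) for every smooth statistic $\Psi_0$, and also in (A), with $n$ in place of $N$.

Each model is the reversible diffusion
$$d\lambda=\sqrt{2/(\beta n)}\,dB+(\beta n)^{-1}\nabla\log\mathsf p(\lambda)\,dt,\qquad \mathsf p\propto\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\frac\beta2\sum\mathcal V(\lambda_i)}.$$
On the line $\mathcal V$ is quadratic. On the circle $\mathcal V=0$ and distances are chordal. The equation is well posed for all $\beta>0$ [CL]. Denote its generator by $L$ and its semigroup by $P_t$.

Let $\kappa(z)=1/z$ on the line and $\kappa(z)=\frac12\cot\frac z2$ on the circle. Put
$$S(z)=\sum_i\kappa(z-\lambda_i),\quad g(z)=n\!\int\!\kappa(z-y)\rho(y)dy,\quad\tilde g=\mathcal V'-g,\quad D=S-g=\Phi'.$$
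Extend these functions and $\Phi$ to the lower half-plane by conjugation. In (H), $g=Nu$ and $\tilde g=N/u$. In (C), $\tilde g=-g=iN/2$. Thus $\operatorname{Im}\tilde g>0>\operatorname{Im}S$ in the upper half-plane. On $\mathcal R$, and on slightly larger regions,
$$|\mathcal V''|+|g'|\le Cn,\qquad\operatorname{Im}\tilde g\ge cn,\qquad g(x+i0)=\tfrac12\mathcal V'(x)-i\pi n\rho(x),\qquad\rho\asymp1.\tag{2.2}$$

For a vector field $v$ put $\operatorname{div}v=\sum_i\partial_iv_i+v\cdot\nabla\log\mathsf p$. Let $v_z=(\kappa(z-\lambda_i))_i$. Integration by parts gives the loop equation
$$\mathbb E[G\operatorname{div}v_z+v_z\cdot\nabla G]=0\tag{2.3}$$
for locally Lipschitz $G$ such that $G$ and $\nabla G$ grow polynomially. Partial fractions, or the addition formula for the cotangent, give
$$\operatorname{div}v_z=\tfrac\beta2\,D\,(S-\tilde g)+(\tfrac\beta2-1)S',\qquad L\Phi(z)=-(\beta n)^{-1}\operatorname{div}v_z,\tag{2.4}$$
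$$v_z\cdot\nabla\Phi(w)=\kappa(z-w)\big(S(z)-S(w)\big)+O(n+|D(z)|).\tag{2.5}$$
The error in (2.5) is present only on the circle. Termwise comparison gives
$$\sum_i|\kappa'(z-\lambda_i)|\le\frac{|\operatorname{Im}S(z)|}\eta,\qquad\sum_i|(\kappa\kappa')(z-\lambda_i)|\le\frac{|\operatorname{Im}S(z)|}{\eta^2}.\tag{2.6}$$

**Lemma 2.1.** *For $G\ge0$ and $p>1$,*
$$(P_tG(\lambda))^p\le P_t(G^p)(\lambda')\exp\frac{\beta np|\lambda-\lambda'|^2}{4(p-1)t}.\tag{2.7}$$
*If $G$ and $1/G$ grow polynomially, then $P_tG$ is locally Lipschitz and*
$$|\nabla\log P_tG(\lambda)|^2\le\frac{\beta n}t\,\mathrm{Ent}(\lambda),\tag{2.8}$$
*where $\mathrm{Ent}(\lambda)$ is the relative entropy of $G\,P_t(\lambda,\cdot)/P_tG(\lambda)$ with respect to $P_t(\lambda,\cdot)$.*

*Proof.* The function $-\log\mathsf p$ is convex on the ordered chamber. On the circle, lift to $\lambda_1<\dots<\lambda_N<\lambda_1+2\pi$. Then (2.7) is Wang's Harnack inequality for convex potentials [Wa]. It holds for the Moreau–Yosida regularizations of $-\log \mathsf p$, and the corresponding diffusions converge to ours [Ce].

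Now take $s=|\lambda-\lambda'|$ and $p=1+cs$, and expand:
$$\log P_tG(\lambda)-\log P_tG(\lambda')\le s\Big(c\,\mathrm{Ent}(\lambda')+\frac{\beta n}{4tc}\Big)+O(s^2),$$
locally uniformly. Optimizing $c$ gives (2.8). ∎

## 3. Local estimates

We write $\|\cdot\|_{\psi_1}$ and $\|\cdot\|_{\psi_2}$ for the sub-exponential and sub-Gaussian norms. The letter $\zeta$ denotes a random variable, changing from line to line, with $\zeta\ge1$ and $\|\zeta\|_{\psi_1}\le C$.

The next lemma is a version of the optimal local law of [BMP], and its proof is a variant of theirs.

**Lemma 3.1.** *For all $\eta>0$, $\ \|\eta D(z)\|_{\psi_2}+\|\eta^2D'(z)\|_{\psi_2}\le C\big(1+(\eta\operatorname{Im}\tilde g(z))^{-1}\big)$.*

*Proof.* Put $Y=\eta D$ and $B=S-\tilde g$, so that $|B|\ge|\operatorname{Im}S|+\operatorname{Im}\tilde g$. By (2.6), $|S'|\le|B|/\eta$, while $|v_z\cdot\nabla S|$ and $|v_z\cdot\nabla\bar S|$ are at most $|B|/\eta^2$. Apply (2.3) with $G=\bar Y|Y|^{2p-2}/B$, $p\in\mathbb N$:
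$$\tfrac\beta2\mathbb E|Y|^{2p}\le\Big(|\tfrac\beta2-1|+\frac1{\eta\operatorname{Im}\tilde g}\Big)\mathbb E|Y|^{2p-1}+(2p-1)\mathbb E|Y|^{2p-2}.$$
Hence $\|Y\|_{2p}\le C(\sqrt p+(\eta\operatorname{Im}\tilde g)^{-1})$. For $D'$ use Cauchy's formula and Harnack's inequality for the positive harmonic function $\operatorname{Im}\tilde g$. ∎

For $x\in J$ let $y_j=n(\lambda_j-x)$, extended periodically in (C). Put
$$\zeta_x=1+n^{-1}|D(x+i/n)|,\qquad W(x)=\sum_j\log_+(1/|y_j|).$$
Then $\|\zeta_x\|_{\psi_2}\le C$, and $\sum_j(1+y_j^2)^{-1}=n^{-1}|\operatorname{Im}S(x+i/n)|\le C\zeta_x$.

Let $\delta=s/n$ with $0\le s\le1$. Since $s/|is-y|\le1/|i-y|$,
$$\delta|S(x+i\delta)-S(x+i/n)|\le\sum_j(1+y_j^2)^{-1}.$$
So $\delta|D(x+i\delta)|\le C\zeta_x$. Together with Lemma 3.1, this gives
$$\eta|D(z)|+\eta^2|D'(z)|\le\zeta\quad\text{for each }z\in\mathcal R.\tag{3.1}$$
Integrating the sub-Gaussian bound gives, for $1/n\le\eta\le\eta'\le\eta_0$ and any $A>0$,
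$$\log\mathbb E\,e^{A|\Phi(x+i\eta)-\Phi(x+i\eta')|}\le C_A\log^2(e\eta'/\eta).\tag{3.2}$$
By (2.2), (2.4) and (3.1),
$$\operatorname{div}v_z=-i\pi\beta n\rho(x)D(z)+O\big((n+\eta^{-2})\zeta^2\big),\qquad z\in\mathcal R.\tag{3.3}$$

Next, with $w_j=i(1-s)/(i-y_j)$,
$$\Phi(x+i\delta)-\Phi(x+\tfrac in)+i(\tfrac1n-\delta)D(x+\tfrac in)=\sum_j[\log(1-w_j)+w_j]+O(1/n).$$
The summand is $O(y_j^{-2})$ for $|y_j|\ge1$, and $\log|is-y_j|+O(1)$ otherwise. Therefore
$$\Phi(x+i\delta)-\Phi(x+i/n)=-W^\delta+O(\zeta_x),\qquad0\le W^\delta\le W(x).\tag{3.4}$$

**Lemma 3.2.** *Let $0<\alpha<1$. Suppose that any two of the points $(t_k,x_k)\in\mathbb R\times J$ satisfy either $|t_k-t_l|\ge1/n$, or $t_k=t_l$ and $|x_k-x_l|\ge4/n$. Let $W_k$ be $W(x_k)$ at time $t_k$. Then $\mathbb E\exp(\alpha\sum_{k\le m}W_k)\le C_{\alpha,m}$.*

*Proof.* We induct on $m$. Let $t_1$ be the earliest time, put $x=x_1$, and choose $p>1$ with $p\alpha<1$. Let $\psi$ be the continuous odd function with $\psi'(y)=|y|^{-p\alpha}$ on $[-1,1]$ that is affine on $[1,2]$ and zero beyond $2$. For small $\theta>0$ put
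$$\mathsf T(y)=y+\tfrac\theta n\psi(n(y-x)).$$
This is an increasing bijection with $\mathsf T'\ge1-C\theta$. Apply it to each particle, and let $\mathcal J=\mathsf p(\mathsf T\lambda)\prod_i\mathsf T'(\lambda_i)/\mathsf p(\lambda)$. We claim that
$$\log\mathcal J\ge p\alpha W_1-C_\theta\zeta_x-C\theta\zeta_x^2.\tag{3.5}$$

There are $O(\zeta_x)$ particles with $|y_i|\le4$. So the Jacobian contributes at least $p\alpha W_1-C_\theta\zeta_x$, and pairs of these particles contribute at least $-C\theta\zeta_x^2$.

A particle with $|y_i|\le2$ moves by some $s_i=O(\theta/n)$. Its interaction with a particle having $|y_j|>4$ changes by $\beta s_i\operatorname{Re}\kappa(x+i/n-\lambda_j)+O(\theta y_j^{-2})$. By (2.2), the sum over $j$ is $\frac\beta2s_i\mathcal V'(x)+O(\theta\zeta_x)$. The change in the potential cancels the main term. This proves (3.5).

Let $G=\exp(\alpha\sum_{k\ge2}W_k)$. Let $U$ and $U_p$ be the conditional expectations of $G$ and $G^p$ given $\lambda(t_1)$. The map $\mathsf T$ does not change the factors of $G$ at time $t_1$, and $|\mathsf T\lambda-\lambda|^2\le C\zeta_x/n^2$. So (2.7) gives $U(\lambda)^p\le e^{C\zeta_x}U_p(\mathsf T\lambda)$.

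Since $\mathbb E[\mathcal J\,U_p\circ\mathsf T]=\mathbb EG^p$, Hölder's inequality yields
$$\mathbb E[e^{\alpha W_1}G]\le\|G\|_p\Big(\mathbb E\exp\frac{C_\theta\zeta_x+C\theta\zeta_x^2}{p-1}\Big)^{1-1/p}.$$
The last factor is bounded for small $\theta$, and $\|G\|_p$ is bounded by induction. ∎

## 4. Gaussian estimates

**Proposition 4.1.**

(a) *Smooth statistics converge jointly in law to their Gaussian counterparts, and have bounded exponential moments of all orders.*

(b) *Let $\Psi=\sum_j\operatorname{Re}\bar c_j\Phi_{t_j}(z_j)$, with $z_j\in\mathcal R$, boundedly many terms and bounded coefficients. Let $\sigma^2$ be the variance of the same expression in $\varphi$, and let $r=\min\operatorname{Im}z_j$. For each $\theta>0$ there is $C$ such that, if $nr\ge C\log^4(e/r)$,*
$$\log\mathbb Ee^\Psi\le(1+\theta)\sigma^2/2+C.$$

(c) *For $z\in\mathcal R$ with $n\eta\ge1$, $\ \mathbb E\Phi(z)=\mathbb E\varphi(z)+O(1/(n\eta))$.*

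*Proof.* We use the method of characteristics, as in [HL]. Work in the original coordinates of (H) or (C); the regime (A) is only a rescaling. Given $(t,z)$, define $z_\tau$ for $\tau\le t$ by $u(z_\tau)=e^{-(t-\tau)/2}u(z)$. Then $\dot z_\tau=(g-\tilde g)/2N$. By (2.4) and Itô's formula,
$$d\Phi_\tau(z_\tau)=\sqrt{\tfrac2{\beta N}}\,\nabla\Phi(z_\tau)\cdot dB-\frac1N\Big[\frac{D^2}2+\Big(\frac12-\frac1\beta\Big)(D'+g')\Big](z_\tau)\,d\tau.$$
By stationarity, $\Phi_\tau(z_\tau)\to0$ in probability as $\tau\to-\infty$. The $g'$ term integrates to $\mathbb E\varphi(z)$, since $g'/N=u^2/(u^2-1)$ in (H) and $g'=0$ in (C).

On the line write $u(z)=e^{-s-i\vartheta}$ and $\Lambda=2Ns\sin^2\vartheta$. Then $\operatorname{Im}z=2\sinh s\sin\vartheta$ and $\operatorname{Im}\tilde g=Ne^s\sin\vartheta$. On the circle put $\Lambda=N\operatorname{Im}z/2$. With $\eta_\tau=\operatorname{Im}z_\tau$, in both cases
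$$\eta_\tau\operatorname{Im}\tilde g(z_\tau)\ge\Lambda,\qquad\frac1N\int_{-\infty}^t\frac{d\tau}{\eta_\tau^2}\le\frac1\Lambda.$$
For a point $x+i\eta$ of $\mathcal R$ we have $\Lambda\asymp n\eta$, also in (A). By Lemma 3.1, the $D^2$ and $D'$ terms have an integral of $\psi_1$-norm $O(1/\Lambda)$.

The brackets of the martingale terms are integrals of $\frac2{\beta N}\nabla\Phi(z_\tau)\cdot\nabla\Phi(w_\tau)$, with $w_\tau$ possibly conjugated. Replace the empirical measure by $N\rho$. The integrand becomes $\frac2\beta\frac{uu'}{1-uu'}$, where $u=u(z_\tau)$ and $u'$ is $u(w_\tau)$ or its conjugate. The exception is the unconjugated term in (C), which becomes zero. Integration gives (1.1).

On the line, the replacement error is $\frac2{\beta N}\frac{D(z_\tau)-D(w_\tau)}{z_\tau-w_\tau}$ up to sign. Its $\psi_2$-norm is at most $C/(N\eta_*^2)$, where $\eta_*$ is the smaller height. On the circle, the addition formula gives the bound $C(1+\eta_*^{-2})/N$. There the integrand is also $O(e^{-\eta_*})$ deterministically, which we use once $\eta_*>\log N$.

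Hence $\Psi$ equals its Gaussian mean, which is bounded, plus $\mathcal M+\mathcal E$. Here $\mathcal M$ is the terminal value of a continuous square-integrable martingale, and
$$\|\mathcal E\|_{\psi_1}\le\frac C{nr},\qquad\|\langle\mathcal M\rangle-\sigma^2\|_{\psi_1}\le\frac C{nr}+\frac{C\log N}N.$$
This gives (c) and, by the martingale central limit theorem, convergence in law. For $p=1+\theta$ with conjugate exponent $p'$,
$$\mathbb Ee^{\mathcal M+\mathcal E}\le\big(\mathbb Ee^{p\mathcal M-p^2\langle\mathcal M\rangle/2}\big)^{1/p}\big\|e^{p\langle\mathcal M\rangle/2+\mathcal E}\big\|_{p'}\le2e^{p\sigma^2/2}$$
once $nr$ is large. This gives (b).

In (H) and (C) the argument applies at any fixed points of the upper half-plane. By the Helffer–Sjöstrand formula, $F_t(f)$ is an integral of $D_t$ over a bounded set against a weight $O(\eta^4)$. Lemma 3.1 gives $\|D\|_{\psi_2}\le C\eta^{-3}$ on that set. So (a) extends to the terms $F_t(f)$. ∎

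## 5. The interpolation

Take points $(t_k,x_k)$, exponents $q_k$ with $a_k>-1$, and a smooth statistic $\Psi_0$. For $0<d\le\eta_0$, call these data *$d$-separated* if:

* any two times that occur are equal or differ by at least $d$;
* singularities at the same time are at distance at least $d$;
* every point $w$ occurring in $\Psi_0$ has $\operatorname{Im}w\ge d$.

Constants below do not depend on $d$. We assume that $nd$ exceeds a large constant.

For $3\le M\le\sqrt{nd}$ put $\eta_-=M/n$ and $\eta_+=d/M$. For $0\le\delta\le1/n$ define
$$\Psi=\Psi_0+\sum_k\operatorname{Re}\bar q_k\big[\Phi_{t_k}(x_k+i\delta)-\Phi_{t_k}(x_k+i\eta_-)+\Phi_{t_k}(x_k+i\eta_+)\big],\qquad Z_\delta(M,x)=\mathbb Ee^\Psi.$$
The left side of (1.3) is $Z_0(\sqrt{nd},x)$.

**Proposition 5.1.** *For $d$-separated data there are points $x'_k$, with $|x'_k-x_k|\le C\log(nd)/n$, such that*
$$\log\frac{Z_0(\sqrt{nd},x)}{Z_0(M,x')}=\sum_k\gamma_k^2\,\log\frac{2\sqrt{nd}/M}{1+M^2/(nd)}+O\Big(\frac{\log^4(M/d)}{\sqrt M}\Big).$$

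*Proof.* Steps 1–3 hold uniformly when each $x_k$ is moved by at most $d/4$ within $J$. Put $h=\log^2(M/d)$. Let $\langle\cdot\rangle$ denote expectation under $d\mathbb Q=e^\Psi d\mathbb P/Z_\delta$.

**Step 1: entropy.** Use (3.4) and Lemma 3.2 below height $1/n$. Use (3.2) between heights $1/n$ and $\eta_-$, and between $\eta_+$ (or $\operatorname{Im}w$) and $\eta_0$. Use Proposition 4.1 for what remains. By Hölder's inequality, for some $p>1$,
$$\log\mathbb Ee^{p\Psi}\le Ch,\qquad\mathbb E\Psi\ge-Ch.\tag{5.1}$$
Jensen's inequality then gives $\|d\mathbb Q/d\mathbb P\|_p\le e^{Ch}$. Hence $\mathbb Q(\zeta>s)\le e^{Ch-cs}$, and
$$\langle\zeta^2\rangle\le Ch^2,\qquad\mathrm{Ent}(\mathbb Q\,|\,\mathbb P)\le Ch.\tag{5.2}$$
By (5.1), $Z_\delta\to Z_0$ as $\delta\to0$ for fixed $n$. So we may take $\delta>0$, provided $x'$ does not depend on $\delta$. Then $Z=Z_\delta$ is $C^1$ in $(M,x)$, and $e^{\pm\Psi}$ grow polynomially in the particles.

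**Step 2: the other times.** Fix $k$ and put $t=t_k$. Split $\Psi=\Psi^-+\Psi^t+\Psi^+$ into the terms before, at and after time $t$. Put $U^\pm(\lambda)=\mathbb E[e^{\Psi^\pm}\mid\lambda(t)=\lambda]$ and $U=U^+U^-$. By the Markov property, $\lambda(t)$ has $\mathbb Q$-density $e^{\Psi^t}U\mathsf p/Z$.

If there is a next time $t+\tau$, then $\tau\ge d$ and $U^+=P_\tau G$ for a positive $G$. Under $\mathbb Q$, the conditional law of $\lambda(t+\tau)$ given $\lambda(t)=\lambda$ is $G\,P_\tau(\lambda,\cdot)/U^+(\lambda)$. By the chain rule for entropy, the $\mathbb Q$-average of the entropy in (2.8) is at most $\mathrm{Ent}(\mathbb Q\,|\,\mathbb P)$. Reversibility gives the same for $U^-$. Thus
$$\langle|\nabla\log U|^2\rangle\le Cnh/d.$$

Let $z=x_k+i\eta$ with $\eta\in\{\eta_-,\eta_+\}$. By (2.6) and (3.1), $|v_z|^2\le Cn\zeta/\eta$. Therefore
$$\frac\eta n\langle|v_z\cdot\nabla\log U|\rangle\le Ch\sqrt{\eta/d}\le\frac{Ch}{\sqrt M}.\tag{5.3}$$

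**Step 3: the loop equation.** We let the singularities move with the vector field. Put
$$\mathcal D=v_z\cdot\nabla+\sum_{l:\,t_l=t}\kappa(z-x_l)\partial_{x_l}.$$
Applying (2.3) to $e^{\Psi^t}U$ gives
$$\sum_{l:\,t_l=t}\kappa(z-x_l)\partial_{x_l}\log Z=\langle\operatorname{div}v_z\rangle+\langle\mathcal D\Psi^t\rangle+\langle v_z\cdot\nabla\log U\rangle.\tag{5.4}$$

Let $w=x_l\pm i\eta'$ with $t_l=t$ and $\eta'\in\{\delta,\eta_-,\eta_+\}$. By (2.5),
$$\mathcal D\Phi(w)=\kappa(z-w)(g(z)-g(w))+\kappa(z-w)D(z)+[\kappa(z-x_l)-\kappa(z-w)]D(w)+O(n\zeta).$$
The two terms containing $D$ sum to $O(\zeta/\eta^2)$. Indeed, if $|z-w|\ge\eta/2$, the bracket is $O(\eta'/\eta^2)$ and (3.1) applies. Otherwise $\eta'\asymp\eta$, and we bound $D(z)-D(w)$ by integrating $D'$.

By (2.2), the first term is $O(n/d)$ unless $w=x_k-i\eta'$. In that case it is $-2\pi n\rho(x_k)/(\eta+\eta')+O(n)$.

In $\Psi_0$, a term involving $\Phi(w)$ contributes $O(n\zeta/d)$ by (2.5). A term $F_t(f)$ contributes $O(\sqrt n\,|v_z|)$.

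Multiply (5.4) by $\eta/(\pi\beta n\rho(x_k))$, and note that $\frac\eta n(\frac nd+\eta^{-2})\le2/M$. Using (3.3), (5.2) and (5.3), we obtain
$$-i\eta\langle D_t(z)\rangle=\frac{q_k}\beta\Big[1-\frac\eta{\eta+\eta_-}+\frac\eta{\eta+\eta_+}\Big]+\sum_{l:\,t_l=t}\frac{\eta\,\kappa(z-x_l)}{\pi\beta n\rho(x_k)}\partial_{x_l}\log Z+O\Big(\frac{h^2}{\sqrt M}\Big).\tag{5.5}$$
Here we also used $\eta/(\eta+\delta)=1+O(1/M)$.

**Step 4: transport.** Direct differentiation gives
$$M\partial_M\log Z=\sum_k\sum_\pm\operatorname{Re}\big[-i\bar q_k\eta_\pm\langle D_{t_k}(x_k+i\eta_\pm)\rangle\big].$$
The brackets in (5.5) for $\eta=\eta_-$ and $\eta=\eta_+$ sum to $1+2\eta_-/(\eta_-+\eta_+)$. Hence
$$\Big(M\partial_M-\sum_lc_l(M,x)\partial_{x_l}\Big)\log Z=\sum_k\gamma_k^2\Big(1+\frac{2M^2}{M^2+nd}\Big)+O\Big(\frac{h^2}{\sqrt M}\Big).$$
The coefficients $c_l$ are real, smooth, independent of $\delta$, and $O(1/n)$.

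Solve $M\,dx_l/dM=-c_l$ backwards from $M=\sqrt{nd}$. Each point moves by at most $C\log(nd)/n\le d/4$, and stays in $J$. Integrating along this curve proves the proposition. ∎

## 6. Decoupling and the proofs of Theorems 1 and 2

Let $x_k(n)\to x_k$, where the points $(t_k,x_k)$ are distinct. Let $\Xi_k$ be the point process $\{n(\lambda_i(t_k)-x_k(n))\}$, extended periodically in (C). For $0\le f_k\in C_c^\infty(\mathbb R)$ put $O_k(s)=\exp(-\Xi_k(f_k(\cdot+s)))$.

Each $\Xi_k$ converges in law to $\mathrm{Sine}_\beta$ with intensity $\rho_k=\lim\rho(x_k(n))$. For (H) and (A) this is the theorem of [VV], which allows any energies $E_N$ with $N^{2/3}(2-|E_N|)\to\infty$. For (C) see [KS, Na]. The process $\mathrm{Sine}_\beta$ is tail trivial [AS], hence ergodic. Writing $\bar O_k$ for the $\mathrm{Sine}_\beta$ expectation of $O_k(0)$, we get
$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb E\Big|\frac1R\int_0^RO_k(s)\,ds-\bar O_k\Big|=0.\tag{6.1}$$

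**Proposition 6.1.** *For any smooth statistic $\Psi_0$, the family $(\Xi_1,\dots,\Xi_m,\Psi_0)$ converges in law to independent $\mathrm{Sine}_\beta$ processes and an independent copy of $\Psi_0^G$.*

*Proof.* Put $G=e^{i\Psi_0}\prod_{k\ge2}O_k(0)$. It suffices to prove that $\mathbb E[O_1'(s)G]\to0$ locally uniformly in $s$. Then (6.1) gives $\mathbb E[O_1(0)G]=\bar O_1\mathbb EG+o(1)$, and we conclude by induction.

Fix a small $r>0$ and put $\ell=\log(1/r)$. At time $t_1$ use the vector field $v=(\mathsf v(\lambda_i))_i$, where $x=x_1(n)$ and
$$\mathsf v(y)=-\frac1{n\ell}\int_{r^2}^r\operatorname{Im}\kappa(x+i\eta-y)\,d\eta.$$
We have $0\le\mathsf v\le C/n$ and $\mathbb E\sum_i\mathsf v(\lambda_i)\le Cr$, so $\mathbb E|v|^2\le Cr/n$. Moreover $n\mathsf v(y)=1+O(r)+O_r(|y-x|)$, while $n\mathsf v=O(r)$ near the other singular points at time $t_1$.

Since $\partial_\eta\operatorname{Im}\Phi=\operatorname{Re}D$, (3.3) and Proposition 4.1(a) give
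$$\limsup_n\mathbb E|\operatorname{div}v|\le\frac C\ell\,\mathbb E\big|\operatorname{Im}\big(\varphi(x_1+ir)-\varphi(x_1+ir^2)\big)\big|+Cr\le C\ell^{-1/2}.$$

Apply the loop equation for $v$ to $O_1(s)\,\mathbb E[G\mid\lambda(t_1)]$. The derivative terms are as follows, with errors measured in $L^1$.

* The derivative $v\cdot\nabla O_1(s)$ equals $O_1'(s)+O(r)+o(1)$.
* The factors of $G$ at time $t_1$ contribute $O(r)$.
* The conditional expectations of the past and future factors have gradients $O(\sqrt n)$. This follows from (2.8), applied to real and imaginary parts plus $2$. They contribute $O(\sqrt r)$.

Thus $\limsup_n|\mathbb E[O_1'(s)G]|\le C\ell^{-1/2}$, locally uniformly in $s$. Let $r\to0$. ∎

**The microscopic factor.** Fix $M$ and put $\Theta_k=\Phi_{t_k}(x)-\Phi_{t_k}(x+iM/n)$, with $x=x_k(n)$. For $R\ge M$ let
$$f_R(y)=\log(-y+i0)-\log(iM-y)+\frac{iM}{iR-y}.$$
By (2.2),
$$\Theta_k+\frac{iM}nD(x+iR/n)=\Xi_k(f_R)+O(MR/n).$$
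The added term has $L^1$-norm $O(M/R)$. The function $f_R$ is continuous away from $0$ and is $O(y^{-2})$ at infinity. For $A\ge1$, the tails satisfy
$$\mathbb E\int_{|y|>A}y^{-2}\,\Xi_k(dy)\le\frac{2\,\mathbb E|\operatorname{Im}S(x+iA/n)|}{nA}\le\frac CA.$$
Hence $\Xi_k(f_R)$ converges jointly with $\Xi_k$, and the limits are Cauchy in $L^1$ as $R\to\infty$. It follows that $\Theta_k$ converges, jointly with the family in Proposition 6.1, to a measurable function of the $k$-th limiting process.

By scaling, the law of this limit depends only on $\rho_kM$. Call the limit $\Theta(\rho_kM)$, and put $e_q(y)=\mathbb E\exp\operatorname{Re}\bar q\,\Theta(y)$.

**Proof of (1.3) in (H), (C) and (A).** Fix $d$ so that the data are $d$-separated, and fix $M$. The points $x_k'$ of Proposition 5.1 tend to $x_k$. The joint convergence above and the uniform integrability in (5.1) give
$$Z_0(M,x')\to\mathcal G(d/M)\prod_ke_{q_k}(\rho_kM).$$
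Write $Z_n$ for the left side of (1.3). Proposition 5.1 yields
$$\limsup_{n\to\infty}\left|\log\frac{Z_n}{\mathcal G(d/M)\prod_k(4nd/M^2)^{\gamma_k^2/2}e_{q_k}(\rho_kM)}\right|\le CM^{-1/3}.\tag{6.2}$$

Apply this first in (C), with one singularity and $\Psi_0=0$. There $Z_n\sim c_\beta(q)n^{\gamma^2/2}$ by (1.2), and $\mathcal G(\eta)=(1-e^{-2\eta})^{-\gamma^2/2}$. Letting $M\to\infty$ gives
$$e_q(y)\sim c_\beta(q)(\pi y)^{\gamma^2/2}\qquad(y\to\infty).$$
Insert this into (6.2) in the general case. Since $(4nd/M^2)\,\pi\rho_kM=(2\pi n\rho_k)(2d/M)$, letting $M\to\infty$ proves (1.3), including the existence of the limit in $\eta$.

The argument applies to convergent sequences of parameters $(x_k,q_k)$, which gives local uniformity. ∎

**Proof of Theorem 2.** In (A), take $q_k=ib_k$ and $n=T^{3/2}$. By (2.1), $\operatorname{Im}\varphi(x+i\eta)$ has limiting variance $\beta^{-1}\log(2|x|/\eta)+o(1)$ as $\eta\to0$, and its mean tends to $\pi(\frac1{2\beta}-\frac14)$. Also $2\pi\rho(x)\to2\sqrt{|x|}$. So (1.3) becomes the formula of Theorem 2, with $\operatorname{Im}\Phi$ in place of $\pi H_T$.

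For the mean, write $\Phi(x)=\Theta_1+\Phi(x+iM/n)$. By uniform integrability, $\mathbb E\Theta_1\to\mathbb E\Theta(\rho_1M)$. This limit is zero, because $\mathbb E\Theta_1=0$ exactly in (C). Proposition 4.1(c), followed by $M\to\infty$, gives $\mathbb E\operatorname{Im}\Phi(x)\to\pi(\frac1{2\beta}-\frac14)$.

To pass to the line ensemble, fix a large $T$ and let $N\to\infty$ with $\varepsilon=\sqrt TN^{-1/3}$. Couple the curves so that they converge almost surely. By Lemma 3.2, almost surely no limiting curve passes through a given point. Hence $\operatorname{Im}\Phi_t(x)\to\pi H_T(t,x)$ almost surely, and all exponential moments converge by (5.1).

Our asymptotics hold along every sequence in (A). Choosing $N=N(T)$ large enough therefore transfers them to $H_T$. Finally, replace $b$ by $b/\sqrt{\log T}$ and use local uniformity to obtain the variance. ∎

## 7. Proof of Theorem 3

We work in (H), (C) or (A). For $\mathbf x=(t,x)\in K$ put $X^r(\mathbf x)=\operatorname{Re}\bar q\,\Phi_t(x+ir)$. A superscript $G$ means that $\Phi$ is replaced by $\varphi$. By (1.1),
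$$\operatorname{Cov}^G(X^r(\mathbf x),X^{r'}(\mathbf x'))=-\gamma^2\log(|\mathbf x-\mathbf x'|+r+r')+O(1).\tag{7.1}$$
By (1.3) and stationarity, $\mathbb Ee^{X(\mathbf x)}\asymp n^{\gamma^2/2}$ uniformly on $K$. Let $\operatorname{sep}(\mathbf x,\mathbf x')$ be $|t-t'|$ if $\dim K=2$, and $|x-x'|$ if $\dim K=1$.

**Lemma 7.1.** *Let $m\in\{1,2\}$, $|c|\le1$ and $1/n\le r\le\eta_0$. Put $d=r$ if $m=1$, and $d=\min(r,\operatorname{sep}(\mathbf x_1,\mathbf x_2))$ if $m=2$. For every $\theta>0$,*
$$\log\mathbb E\,e^{\sum_{k\le m}X(\mathbf x_k)+cX^r(\mathbf x_1)}\le\frac{\sigma^2}2+\theta\log\frac1d+C_\theta,$$
*where $\sigma^2=\operatorname{Var}^G\big(\sum_kX^{1/n}(\mathbf x_k)+cX^r(\mathbf x_1)\big)$.*

*Proof.* Put $M=C_0+\log^{10}(1/d)$, with $C_0$ large, and let $\theta'>0$ be small.

Suppose first that $nd<M^2$. Since $a\ge0$, (3.4) gives $X\le X^{1/n}+C\zeta_x$. Raise all heights to at least $(\log n)^5/n$ using (3.2). Hölder's inequality and Proposition 4.1(b) give the bound $\sigma^2/2+\theta'\log n+C$. This suffices, because $\log n\le2\log(1/d)+C$.

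Otherwise Proposition 5.1 applies with error $O(1)$. The left side is then
$$\log Z_0(M,x')+m\gamma^2\log(\sqrt{nd}/M)+O(1).$$
Remove the microscopic factors from $Z_0(M,x')$ by Hölder's inequality, using (3.2), (3.4) and $a\ge0$. Proposition 4.1(b) gives
$$\log Z_0(M,x')\le(1+\theta')\sigma_M^2/2+C\log^2M.$$
Here $\sigma_M^2$ is the variance with the points $x'_k$ at height $d/M$. By (7.1), it equals $\sigma^2-m\gamma^2\log(nd/M)+O(1)$, and it is $O(\log(M/d))$. Since $\log^2M=o(\log(1/d))$ as $d\to0$, the lemma follows. ∎

**Truncation.** We use the barrier argument of [Be]. Let $\nu_n$ be the measure in part 1. Choose $c\in(0,1)$ with $\gamma^2(c+\frac12)<\dim K$. Let $\nu_n^A$ be the restriction of $\nu_n$ to the points where
$$X^r(\mathbf x)\le(1+c)\gamma^2\log(1/r)+A\quad\text{for all }r=2^{-j}\eta_0\ge1/n.$$
Markov's inequality and Lemma 7.1 with $m=1$ give, for small $\theta$,
$$\mathbb E(\nu_n-\nu_n^A)(K)\le Ce^{-cA}\sum_rr^{\gamma^2c^2/2-\theta}\le Ce^{-cA}.$$

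For two points, use the barrier at a scale $r\asymp\max(|\mathbf x-\mathbf x'|,1/n)$, and apply Lemma 7.1 with coefficient $-1$. There $\sigma^2/2=\gamma^2\log n-\frac{\gamma^2}2\log(1/r)+O(1)$. So the density of $\mathbb E[\nu_n^A\otimes\nu_n^A]$ is at most
$$Ce^A|\mathbf x-\mathbf x'|^{-\gamma^2(c+1/2)}\operatorname{sep}(\mathbf x,\mathbf x')^{-\theta},$$
which is integrable on $K^2$ for small $\theta$.

These two bounds show that $\nu_n(K)$ is uniformly integrable. They also show that every subsequential limit $\nu$ satisfies $\nu\otimes\nu(\operatorname{sep}=0)=0$ almost surely.

**Identification.** Let $Y_n$ be the family of the variables $X^r(\mathbf x)$ over a countable dense set of $(\mathbf x,r)$. Along a subsequence, $(\nu_n,Y_n)\to(\nu,Y)$ in law, with $Y$ Gaussian. The chaos $\nu_\infty$ of the limiting field, normalized to have Lebesgue mean, is a function of $Y$.

Apply (1.3) with one or two singularities, taking for $\Psi_0$ any finite linear combination of coordinates of $Y_n$. Under the corresponding tilt, $Y_n$ converges to $Y$ shifted by its covariance with the field at those points. The total weight tends to $1$ for one point, and to the exponential of the mutual covariance for two points. By the Cameron–Martin formula, these are exactly the one-point and two-point tilts of $\nu_\infty$.

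Lemma 7.1 with coefficient $0$ justifies dominated convergence. Hence
$$\mathbb E[G(Y_n)\nu_n(f)]\to\mathbb E[G(Y)\nu_\infty(f)],\qquad\mathbb E[G(Y_n)\nu_n^{\otimes2}(f_2)]\to\mathbb E[G(Y)\nu_\infty^{\otimes2}(f_2)].$$
Here $G\ge0$ is a bounded continuous cylinder function, $f,f_2\ge0$ are continuous, and $f_2$ vanishes near $\{\operatorname{sep}=0\}$.

Uniform integrability gives $\mathbb E[\nu(f)\mid Y]=\nu_\infty(f)$. Fatou's lemma gives $\mathbb E[\nu^{\otimes2}(f_2)\mid Y]\le\nu_\infty^{\otimes2}(f_2)$. Let $f_2$ increase to $f\otimes f$ off $\{\operatorname{sep}=0\}$. We obtain
$$\mathbb E[\nu(f)^2\mid Y]\le\nu_\infty(f)^2.$$
The conditional variance vanishes, so $\nu=\nu_\infty$. This proves part 1.

**Lower bound for the maximum.** Suppose $\gamma^2<2\dim K$ and let $\theta>0$. By (1.3) for $(1-c)q$, with $c$ small,
$$\mathbb E\,\nu_n\{X\le(\gamma^2-\theta)\log n\}\le Cn^{-c\theta+c^2\gamma^2/2}\to0.$$
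Since $\nu_\infty(K)>0$ almost surely, $\sup_KX\ge(\gamma^2-\theta)\log n$ with probability tending to one. The field is linear in $q$, so letting $\gamma^2\uparrow2\dim K$ gives the lower bound for every $q$.

**Upper bound for the maximum.** Scale $q$ so that $\gamma^2=2\dim K$. Let $x$ range over a grid of mesh $1/n$. For $|x'-x|\le1/n$, (2.6) and Harnack's inequality for $\operatorname{Im}S$ give $\zeta_{x'}\le C\zeta_x$. So (3.4) yields
$$X(t,x')\le C+\max_{\omega^4=1}\Upsilon_\omega(t),\qquad\Upsilon_\omega(t)=X^{1/n}(t,x)+\tfrac Cn\operatorname{Re}\big(\omega D_t(x+i/n)\big).$$
As in the first case of Lemma 7.1, $\mathbb Ee^{p\Upsilon_\omega}\le n^{p^2\gamma^2/2+o(1)}$ for fixed $p$. For $\dim K=1$, a union bound finishes the proof.

For $\dim K=2$, (2.4), (2.6), (3.3) and Cauchy's formula show that $n^{-1}e^{-\Upsilon_\omega}Le^{\Upsilon_\omega}$ has bounded moments of all orders. Dynkin's formula at the hitting time of level $s$, and Hölder's inequality, give
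$$\mathbb P(\sup_t\Upsilon_\omega\ge s)\le e^{-s}\big(\mathbb Ee^{\Upsilon_\omega}+C\,\mathbb E|Le^{\Upsilon_\omega}|\big)\le e^{-s}n^{1+\gamma^2/2+o(1)}.$$
Take $s=(4+\theta)\log n$ and sum over the grid.

**The Airy$_\beta$ line ensemble.** Use the coupling in the proof of Theorem 2. For fixed $T$, the densities of the measures converge in $L^1(\mathbb P\otimes d\mathbf x)$ as $N\to\infty$. This transfers part 1, and the lower bound follows as above.

By continuity of the curves, $\sup_K(\pm H_T)$ is at most the supremum over the rational points of a slightly larger box. So the upper bound transfers too. ∎

## 8. General potentials

We verify in (V) the inputs used in Sections 5–7. There is one time, so Lemma 2.1 is not needed. We use two facts from [BLS], valid for smooth potentials satisfying the other hypotheses of (V).

* **(K1)** For any neighborhood of $[-2,2]$, all particles lie in it with probability at least $1-e^{-cN}$.
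* **(K2)** For real $f\in C_c^\infty$, the Laplace transform of $F(f)$ converges to that of a Gaussian variable.

**Truncation.** Let $V_0(x)=2\int\log|x-y|\rho(y)dy+\mathrm{const}$, normalized so that $V=V_0$ on $[-2,2]$. Take a smooth cutoff $\chi$ equal to $1$ on $[-3,3]$, and put
$$\tilde V=\chi V+(1-\chi)\big(V_0+c\log(2+x^2)\big).$$
For small $c>0$ we have $V_0<\tilde V\le V$ outside $[-2,2]$. So $\tilde V$ has the same equilibrium measure, and its derivatives are bounded.

The $V$-ensemble is the $\tilde V$-ensemble reweighted by a factor in $[0,1]$, which equals $1$ with probability at least $1-e^{-cN}$. By (5.1) for $\tilde V$, the weights in (1.3) have $L^p$-norm at most $e^{C\log^2N}$. It therefore suffices to treat $\tilde V$, which we rename $V$.

**Smooth statistics.** Let $f\ge0$ be smooth, vanish near $[-2,2]$, and grow at most logarithmically. For small $c$, the potential $V-cf$ also satisfies (K1). Let $E$ be the event that all particles lie in a small neighborhood of $[-2,2]$. Then
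$$\mathbb E_Ve^{\frac{\beta N}2c\sum f(\lambda_i)}=\mathbb P_V(E)/\mathbb P_{V-cf}(E)\to1.$$
Hence (K2) extends to smooth functions of logarithmic growth, which gives Proposition 4.1(a).

The functional $f\mapsto\sup_N\log\mathbb Ee^{|F(f)|}$ is finite, convex and lower semicontinuous on the smooth functions supported in $[-3,3]$. By Baire's theorem it is continuous. So the exponential moment bounds are uniform over compact families, and $\|F(f)\|_2\le C\|f\|_{C^j}$ for some $j$.

**Local law.** For small $\eta_0$, (2.2) holds with $\mathcal V=NV$. The formula for $\operatorname{div}v_z$ in (2.4) acquires the term $\frac\beta2N\Delta(z)$, where
$$\Delta(z)=F\Big(\frac{V'(z)-V'(\cdot)}{z-\cdot}\Big).$$
This variable has uniformly bounded exponential moments. Also $|\Delta|\le CN$ and $|\partial_i\Delta|\le C$.

Repeat the proof of Lemma 3.1 with $Y=\eta(D+N\Delta/B)$. Since $|B|\ge cN$, the derivatives of $Y$ and $\bar Y$ along $v_z$ are still $O(|B|/\eta)$. Hence, for $\eta\ge1/N$,
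$$\eta|D|\le|Y|+C\eta|\Delta|,\qquad\|Y\|_{\psi_2}\le C.$$
In particular $\zeta_x$ is sub-Gaussian. Estimates (3.1)–(3.4) and Lemma 3.2 follow as before, and so does Proposition 5.1. Taking expectations in (3.3) shows that $\mathbb E\varphi$ has a bounded derivative on $\mathcal R$.

**Proposition 4.1(b).** For $r\le y\le\eta_0$, let $\Psi_y$ be $\Psi$ with every height below $y$ raised to $y$. Denote the new points by $z_l$ and the Gaussian variance by $\sigma_y^2$. Under the tilt by $e^{\Psi_y}$, (5.2) holds with $h=\log^2(e/y)$. By (2.3), (2.5) and (3.3), for $z$ at height $y$,
$$\langle D(z)\rangle=-\frac1\beta\sum_l\frac{c_l}{z-\bar z_l}+O\Big(h^2\Big(1+\frac1{ny^2}\Big)\Big).$$
By (1.1), $\partial_y\log\mathbb Ee^{\Psi_y}$ therefore equals $\frac12\partial_y\sigma_y^2$ up to the same error. Integration gives
$$\log\mathbb Ee^\Psi=\frac{\sigma^2}2+O\Big(1+\frac{\log^4(e/r)}{nr}\Big).$$

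**Ergodic averages.** We use Shcherbina's change of variables [Sh]. The increasing map $\mathsf T$ sending the semicircle law to $\rho$ is analytic, with $\mathsf T'>0$, on a neighborhood $I$ of $[-2,2]$. Condition the $V$-ensemble to lie in $\mathsf T(I)$ and the Gaussian ensemble to lie in $I$; by (K1) this is harmless.

The law of $\mathsf T^{-1}\lambda$ then has density proportional to $e^{\mathcal Q}$ with respect to the Gaussian ensemble, where
$$\mathcal Q=\frac\beta2(F\otimes F)\Big(\log\frac{\mathsf T(y)-\mathsf T(y')}{y-y'}\Big)+\Big(1-\frac\beta2\Big)F(\log\mathsf T').$$
Here $F$ is centered by the semicircle law. The terms of order $N$ cancel on $[-2,2]$ by the Euler–Lagrange equations, and on $I$ by analyticity.

Expand the smooth kernel in a Fourier series and use $\|F(f)\|_2\le C\|f\|_{C^j}$. This shows that $\mathcal Q$ is tight under both laws. So the normalizing constant is bounded above and below, and the two laws are contiguous. As $\mathsf T$ is asymptotically affine at scale $1/N$, (6.1) passes from (H) to (V).

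The proof of Proposition 6.1 uses no local limit input other than (6.1). Thus Sections 6 and 7 apply, and Theorems 1 and 3 hold in (V). ∎

## References

[AS] T. Assiotis, K. Suzuki, *Sine beta is tail trivial*, arXiv:2610.10849.

[Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. (2017).

[BF] P. Bourgade, H. Falconet, *Liouville quantum gravity from random matrix dynamics*, arXiv:2206.03029.

[BLS] F. Bekerman, T. Leblé, S. Serfaty, *CLT for fluctuations of β-ensembles with general potential*, arXiv:1706.09663.

[BLZ] P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, Geom. Funct. Anal. (2025).

[BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. (2022).

[BNR] P. Bourgade, A. Nikeghbali, A. Rouault, *Circular Jacobi ensembles and deformed Verblunsky coefficients*, IMRN (2009).

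[BWW] N. Berestycki, C. Webb, M. D. Wong, *Random Hermitian matrices and Gaussian multiplicative chaos*, Probab. Theory Related Fields (2018).

[CC] C. Charlier, T. Claeys, *Large gap asymptotics for Airy kernel determinants with discontinuities*, Comm. Math. Phys. (2020).

[Ce] E. Cépa, *Équations différentielles stochastiques multivoques*, Séminaire de Probabilités XXIX (1995).

[CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, Duke Math. J. (2021).

[Ch] C. Charlier, *Asymptotics of Hankel determinants with a one-cut regular potential and Fisher–Hartwig singularities*, IMRN (2019).

[CL] E. Cépa, D. Lépingle, *Diffusing particles with electrostatic repulsion*, Probab. Theory Related Fields (1997); *Brownian particles with electrostatic repulsion on the circle*, ESAIM Probab. Stat. (2001).

[CMNN] R. Chhaibi, P.-L. Méliot, J. Najnudel, A. Nikeghbali, *Fisher–Hartwig asymptotics and critical moments for the circular beta ensemble*, arXiv:2611.02205.

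[DFZ] E. Dimitrov, A. Fu, Z. Zhou, *From the Airy line ensemble to the Gaussian free field*, arXiv:2607.10725.

[DIK] P. Deift, A. Its, I. Krasovsky, *Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher–Hartwig singularities*, Ann. of Math. (2011).

[FF] P. Forrester, N. Frankel, *Applications and generalizations of Fisher–Hartwig asymptotics*, J. Math. Phys. (2004).

[GXZ] V. Gorin, J. Xu, L. Zhang, *Airy$_\beta$ line ensemble and its Laplace transform*, arXiv:2411.10829.

[GZ] V. Gorin, L. Zhang, *Gaussian free field limit for the Airy$_\beta$ line ensemble*, arXiv:2611.05852.

[HL] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields (2019).

[HZ] J. Huang, L. Zhang, *A convergence framework for Airy$_\beta$ line ensemble via pole evolution*, Adv. Math. (2026).

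[J] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. (1998).

[Ke] A. Keles, *Non-intersecting Brownian motions and Gaussian multiplicative chaos*, arXiv:2508.11505.

[Ki] P. Kivimae, *Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles*, Electron. J. Probab. (2024).

[Kr] I. Krasovsky, *Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant*, Duke Math. J. (2007).

[KS] R. Killip, M. Stoiciu, *Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles*, Duke Math. J. (2009).

[LN] G. Lambert, J. Najnudel, *Subcritical multiplicative chaos and the characteristic polynomial of the CβE* (2026).

[Na] F. Nakano, *Level statistics for one-dimensional Schrödinger operators and Gaussian beta ensemble*, J. Stat. Phys. (2014).

[Sh] M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, J. Math. Phys. (2014).

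[VV] B. Valkó, B. Virág, *Continuum limits of random matrices and the Brownian carousel*, Invent. Math. (2009).

[Wa] F.-Y. Wang, *Logarithmic Sobolev inequalities on noncompact Riemannian manifolds*, Probab. Theory Related Fields (1997).

[We] C. Webb, *The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the $L^2$-phase*, Electron. J. Probab. (2015).
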